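\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Qed}{\quad\rule{1ex}{1ex}\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Approximate Counting of Acyclic Orientations\\ with One Source and One Sink}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The acyclic orientations of a graph whose only source and only sink are the ends of a given edge are counted by Crapo's beta invariant. We give a fully polynomial randomized approximation scheme for this invariant, for every matroid, and for the Tutte polynomial at every rational point with $0\le x,y<1$. The proof uses deletion and contraction, the Hodge index theorem for Bergman fans, and a random walk on triples of flags.
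\end{abstract}

\section{Bipolar Orientations}

We will be concerned with estimating a number which Greene and Zaslavsky~\cite{gz} identified exactly. A few definitions are required first. Matroid terminology is that of Oxley's book~\cite{oxley}.

Graphs may have loops and multiple edges. Given an edge $st$ of $G$ with $s\ne t$, an orientation of $G$ is {\it bipolar} if it is acyclic, $s$ is its only source, and $t$ is its only sink. Write $\cB(G,s,t)$ for the set of these orientations.

Let $M$ be a matroid of rank $r$ on a set $E$ with $m\ge1$ elements. Its {\it Tutte polynomial} is
$$
T_M(x,y)=\sum_{S\subseteq E}(x-1)^{r-r(S)}(y-1)^{|S|-r(S)}.
$$
The coefficients are nonnegative, and we write
$$
T_M(x,0)=b_1x+b_2x^2+\cdots+b_rx^r,
$$
with $b_k=0$ for $k>r$. The $b_k$ form the $h$-vector of the broken circuit complex, read backwards. The first one, $\beta(M)=b_1$, is the {\it beta invariant}. When $m\ge2$ it is unchanged by duality, and it is positive exactly when $M$ is connected~\cite{crapo}. A graph will be identified with its cycle matroid.

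\begin{theorem}[Greene-Zaslavsky]\label{gz}
If $G$ has no isolated vertices, then
$$
|\cB(G,s,t)|=\beta(G).\Qed
$$
\end{theorem}

The beta invariant also counts the bounded regions of a real affine hyperplane arrangement~\cite{zas}. Computing it exactly is \#P-hard~\cite{annan}, so one looks for a {\it fully polynomial randomized approximation scheme} (FPRAS). This is an algorithm which, with probability at least $3/4$, returns the answer with relative error at most $\eps$, in time polynomial in the size of the input and $1/\eps$. Matroids will be given by independence oracles.

The problem of deciding at which points the Tutte polynomial has an FPRAS goes back to Welsh~\cite{welsh}. Goldberg and Jerrum~\cite{gj} ruled one out, unless $\mathrm{NP}=\mathrm{RP}$, in much of the plane outside the quadrant $x,y\ge0$. For $x,y\ge1$ there are schemes when $(x-1)(y-1)=2$, for graphs~\cite{ising}, and when $(x-1)(y-1)\le1$~\cite{alov}. Very recently Guo and Mousa~\cite{gm}, and Arenas and Schild~\cite{as}, gave schemes for $T_M(1,0)$. For a connected graph this is the number of acyclic orientations with a prescribed unique sink, and their results also cover the number $T_G(2,0)$ of all acyclic orientations. As far as we know, no scheme has been given for $\beta$, or for any point of the square $0\le x,y<1$ other than the trivial one at the origin. We settle both cases.

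\begin{theorem}\label{coef}
There is an FPRAS which, given $M$ and $k$, approximates $b_k(M)$. In particular, there is an FPRAS for the beta invariant and for the number of bipolar orientations of a graph.
\end{theorem}

\begin{theorem}\label{square}
For all fixed rational $x,y$ with $0\le x,y<1$, there is an FPRAS for $T_M(x,y)$.
\end{theorem}

The two sides of the square which meet at the origin give the chromatic and flow polynomials on the interval $(0,1)$. The running times are polynomials of high degree, which we have not tried to lower.

Orientations with a unique sink were treated by Gebhard and Sagan~\cite{gs}. They take such an orientation apart one edge at a time, by deleting or contracting an arc at the sink, so that the count obeys a recursion with no cancellation. In the next section we carry this over to two poles. There the recursion turns counting into sampling. In the same section we bound the ratios $b_{k+1}/b_k$ and reduce Theorem~\ref{square} to Theorem~\ref{coef}.

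A complete flag of flats of $M$ records a sequence of contractions, and a flag in the dual $M^*$ records a sequence of deletions. In Section~\ref{fans} we use a theorem of Ardila, Denham, and Huh~\cite{adh} to write $b_k$ as a weighted sum over such flags. Many of the weights are zero, so we raise them slightly to make every state available. The ratio bound shows that this hardly changes the sum. A similar role is played by near-perfect matchings in the work of Jerrum and Sinclair~\cite{js}.

In Section~\ref{poin} we prove a Poincar\'e inequality for the new weights, and in the last section we convert it into a rapidly mixing walk. A walk on the flags of one matroid was proposed by Leake, Lindberg, and Oveis Gharan~\cite{llo} and analyzed in~\cite{as}, also with a small perturbation of the weights. Those weights are products along the flag. Ours are determinants which couple three flags, and the analysis is different.

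\section{Deletion and Contraction}

Recall that if $e$ is neither a loop nor a coloop then
\begin{equation}\label{dc}
T_M=T_{M\setminus e}+T_{M/e}.
\end{equation}
Here is the bipolar form of the bijection in~\cite[Lemma 2.2]{gs}. The vertex formed by contracting an edge at $t$ is again called $t$.

\begin{lemma}\label{bij}
Let $e=ut$ be an edge, where $u\notin\{s,t\}$ has degree at least two. Send $D\in\cB(G,s,t)$ to $D\setminus e$ if $u$ has an outgoing arc other than $e$, and to $D/e$ otherwise. This is a bijection onto $\cB(G\setminus e,s,t)\uplus\cB(G/e,s,t)$.
\end{lemma}

\pf In the first case deleting $e$ creates no sink. It creates no source either, since $t$ keeps its arc from $s$. Adding the arc from $u$ to $t$ reverses this step.

In the second case all other edges at $u$ point toward $u$, so contraction simply enlarges the sink. Conversely, take a bipolar orientation of $G/e$, split the sink into $u$ and $t$, and direct $e$ toward $t$. No cycle appears, and $u$ is not a source because it has a second edge.\Qed

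\begin{corollary}
If $\cB(G,s,t)$ is nonempty, one can sample from it, within total variation distance $\eps$ of the uniform distribution, in time polynomial in the size of $G$ and $1/\eps$.
\end{corollary}

\pf If $s$ and $t$ are the only vertices, there is no choice to make. Otherwise an edge as in Lemma~\ref{bij} exists, namely the last arc of a longest directed path in any bipolar orientation. Use Theorems~\ref{gz} and~\ref{coef} to estimate the sizes of the two sets in the lemma, with relative error and failure probability $O(\eps/m)$. An empty set is recognized exactly by a connectivity test. Choose one set in proportion to the estimates, sample from it recursively, and invert the bijection. The recursion has depth at most $m$.\Qed

The next estimate is the only place where connectivity enters the main proof. Bounds of this kind were also obtained by Swartz~\cite{swartz}.

\begin{lemma}\label{ratio}
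If $M$ is connected and $m\ge2$, then $b_{k+1}\le m\,b_k$ for all $k\ge1$.
\end{lemma}

\pf The sequence $b_1,\ldots,b_r$ is positive and log-concave~\cite{adh}. So it is enough to prove $b_2\le(m-2)b_1$, which we do by induction. For $m=2$ we have $T_M(x,0)=x$. Let $m\ge3$ and pick any $e\in E$. If $M\setminus e$ and $M/e$ are both connected, add their inequalities using~(\ref{dc}).

Suppose $M/e$ is disconnected. Then $M$ is the parallel connection along $e$ of connected matroids $M_1,M_2$ with $m_1,m_2\ge2$ elements, where $m_1+m_2=m+1$, and
$$
T_M(x,0)=T_{M_1}(x,0)\,T_{M_2}(x,0)/x;
$$
see~\cite{bry} and~\cite[Section 7.1]{oxley}. Hence $b_1$ is multiplicative and $b_2/b_1$ is additive. This gives $b_2/b_1\le m_1+m_2-4=m-3$.

Finally, suppose $M/e$ is connected and $M\setminus e$ is not. By duality, $M$ is a series connection of connected matroids $M_1,M_2$, with $b_1(M)=b_1(M_1)b_1(M_2)$ and $M\setminus e=(M_1\setminus e)\oplus(M_2\setminus e)$. By~(\ref{dc}),
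$$
b_2(M\setminus e)=b_1(M_1\setminus e)\,b_1(M_2\setminus e)\le b_1(M).
$$
Also $b_2(M/e)\le(m-3)b_1(M/e)\le(m-3)b_1(M)$. Adding the two bounds finishes the induction.\Qed

We can now explain why the second main theorem follows from the first. The method is that of Jaeger, Vertigan, and Welsh~\cite{jvw}, who used tensor products to move along a hyperbola. Let $U_{k,n}$ denote the uniform matroid of rank $k$ on $n$ elements.

\medskip
\noindent{\bf Proof of Theorem~\ref{square}, assuming Theorem~\ref{coef}.}
The case $y=0$ is immediate, and $x=0$ follows by duality. So let $0<x,y<1$. Loops and coloops contribute known factors and may be removed. Put $q=(1-x)(1-y)$ and $x_0=1-q$.

For integers $2\le k<n$, replace each $e\in E$ by a set $E_e$ of $n$ new elements. Define a matroid $M'$ by
$$
r'(S)=\sum_{e\in E}\min(|S\cap E_e|,k-1)+r(\{e:|S\cap E_e|\ge k\}).
$$
This is the tensor product of $M$ with $U_{k,n+1}$. Let $a=T_{U_{k,n}}(x_0,0)$ and $c=T_{U_{k-1,n}}(x_0,0)$, and set $\lambda=c/a$. Brylawski's tensor product formula~\cite{bry2,jvw} reads
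$$
T_{M'}(x_0,0)=\Bigl(\frac{a+c}{x_0}\Bigr)^{m-r}\Bigl(\frac{a+qc}{x_0}\Bigr)^{r}\,
T_M\Bigl(\frac{x_0}{1+q\lambda},\frac{x_0\lambda}{1+\lambda}\Bigr).
$$
The point on the right is $(x,y)$ when $\lambda$ equals $\lambda_0=y/(x(1-y))$.

We have $a=\sum_{i=1}^k a_i$, where $a_i=\binom{n-i-1}{k-i}x_0^i$, and $c=\sum_i a_i(k-i)/(n-k)$. Since $a_{i+1}\le x_0a_i$, the mean of $i$ with weights $a_i$ lies between $1$ and $1/q$. Taking $k=\lceil\lambda_0D\rceil+1$ and $n=k+D$ therefore gives $\lambda=\lambda_0+O(1/D)$. Now $T_M$ has nonnegative coefficients and total degree at most $m$. So if $D$ is a large enough constant times $m/\eps$, the last factor is within relative error $\eps/3$ of $T_M(x,y)$. Theorem~\ref{coef} approximates the left side.\Qed

\section{Bergman Fans}\label{fans}

We start with the facts about fans that will be needed. Fix an element $0\in E$, and identify $\R^E/\R(1,\ldots,1)$ with $N=\{z\in\R^E:z_0=0\}$, whose lattice consists of the integer points. The {\it Bergman fan} $\Sigma_M\subseteq N$ of a loopless matroid has one cone for each chain of nonempty proper flats, generated by the classes of their indicator vectors. It has dimension $r-1$, and the generators of each cone are part of a lattice basis.

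A {\it weighted fan} $Y$ is a pure rational fan with a real weight $Y(\sigma)$ on each maximal cone. If $\tau$ is a facet of $\sigma$, choose a lattice vector $u_{\sigma/\tau}$ in the span of $\sigma$ which points into $\sigma$ and generates the lattice of that span modulo the span of $\tau$. The fan is {\it balanced} if $\sum_{\sigma\supset\tau}Y(\sigma)u_{\sigma/\tau}$ always lies in the span of $\tau$. Bergman fans and their products, with all weights 1, are balanced.

A function on $Y$ is {\it piecewise linear} if it is continuous and is linear on each cone of some rational subdivision. After passing to that subdivision, it defines a balanced fan $f\cdot Y$ of one dimension less by
\begin{equation}\label{div}
(f\cdot Y)(\tau)=\sum_{\sigma\supset\tau}Y(\sigma)f_\sigma(u_{\sigma/\tau})-f_\tau\Bigl(\sum_{\sigma\supset\tau}Y(\sigma)u_{\sigma/\tau}\Bigr),
\end{equation}
where $f_\sigma$ is the linear function agreeing with $f$ on $\sigma$. The {\it degree} of a fan of dimension zero is its weight. The following facts are standard~\cite{ar,fs,hk}. We write $a^+=\max(a,0)$.

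\medskip
(F1) The product is commutative and multilinear, vanishes on linear functions, and satisfies the projection formula. Convex functions on the ambient space preserve nonnegativity of the weights. If $Y$ has nonnegative weights, then the degree of a product of such functions with $Y$ is monotone in each function.

\medskip
(F2) Let $Y$ have dimension $j$, and let $A$ be a linear map to $\R^j$ with rows $a_1,\ldots,a_j$. Let $A_\sigma$ be its matrix in a lattice basis of the span of $\sigma$, and let $\xi$ be a standard Gaussian vector in $\R^j$. Define
$$
\deg(A,Y)=\sum_\sigma Y(\sigma)\,|\det A_\sigma|\,\Pr(\xi\in A\sigma).
$$
This is continuous in $A$. For rational $A$ it equals $\deg(a_1^+\cdots a_j^+\cdot Y)$, and it may be computed with any fixed generic $\xi$.

\medskip
(F3) Let $\gamma(z)=-\min_e z_e$. If $r\ge2$ then $\gamma\cdot\Sigma_M=\Sigma_{\Tr M}$, where $\Tr$ denotes truncation. In particular $\gamma^j\cdot N=\Sigma_{U_{m-j,m}}$. By the fan displacement rule, if $Y\subseteq N$ has dimension $j$ then $\deg(\gamma^j\cdot Y)$ is the degree of the map $(p,v)\mapsto p-v$ on $Y\times\Sigma_{U_{m-j,m}}$.

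\medskip
We also need two deep theorems. The first is the Hodge-Riemann relation in degree one. It was proved for Bergman fans by Adiprasito, Huh, and Katz~\cite{ahk}, and extended to products and subdivisions in~\cite[Theorem 1.6 and Section 5]{adh}. The form below follows by passing to a subdivision contained in a projective simplicial fan and writing $\ell$ as a limit of strictly convex functions.

\begin{theorem}[Hodge Index Theorem]\label{hodge}
Let $X$ be a product of Bergman fans, of dimension $d\ge2$. If $f$ is piecewise linear on $X$, and $\ell$ is convex and piecewise linear on the ambient space, then
$$
\deg(f^2\ell^{d-2}\cdot X)\,\deg(\ell^d\cdot X)\le\deg(f\ell^{d-1}\cdot X)^2.\Qed
$$
\end{theorem}

The second is~\cite[Theorem 1.2]{adh}. The case $k=0$ is also treated in~\cite{aep}. On $N\times N$ put $\gamma=\gamma(z)$ and $\delta=\gamma(z+w)$.

\begin{theorem}[Ardila-Denham-Huh]\label{adhthm}
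If $M$ has no loops or coloops and $0\le k\le r-1$, then
$$
b_{k+1}=\deg\bigl(\gamma^k\delta^{m-2-k}\cdot(\Sigma_M\times\Sigma_{M^*})\bigr).\Qed
$$
\end{theorem}

We now define the quantity that our algorithm will actually estimate. Let $\psi$ be a positive semidefinite quadratic form on the ambient space of $Y$. Suppose $\psi$ is definite on the span of $\sigma$. Let $c_\sigma$ be the covolume of the lattice in that span, and let $\angle\sigma$ be the standard Gaussian measure of $\sigma$ there, both taken with respect to $\psi$. The {\it mass} of $Y$ is
$$
V(Y,\psi)=\sum_\sigma Y(\sigma)\,c_\sigma\,\angle\sigma,
$$
where cones on whose span $\psi$ is degenerate contribute zero.

From now on $X$ is a product of three Bergman fans of loopless matroids on $E$, and $d=\dim X\ge2$. For a maximal cone $\sigma$, list its generators $u_1,\ldots,u_d$ by factor and then by rank. Put $p_\sigma(t)=\sum t_iu_i$, and let $G_\sigma$ be the Gram matrix of the $u_i$ with respect to $\psi$. Then
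\begin{equation}\label{mass}
V(X,\psi)=(2\pi)^{-d/2}\sum_\sigma\det G_\sigma\int_{\R_{\ge0}^d}e^{-\psi(p_\sigma(t))/2}\,dt.
\end{equation}

\begin{lemma}\label{masslem}
The mass has the following properties.
\begin{enumerate}
\item[(a)] Let $Y$ have dimension $j$, and let the rows of $A$ be independent centered Gaussian linear forms $a$ with $\Ex\,a(p)^2=\psi(p)$. Then $\Ex\deg(A,Y)=\kappa_jV(Y,\psi)$, where $\kappa_j>0$ depends only on $j$.
\item[(b)] If $\psi\le\psi'$ then $V(X,\psi)\le V(X,\psi')$.
\item[(c)] If $\psi(p)=\|Ap\|^2$, then $V(X,\psi)\le\sum_I\deg(A_I,X)$, where $A_I$ runs over all choices of $d$ rows of $A$. Equality holds if $A$ has exactly $d$ rows.
\end{enumerate}
\end{lemma}

\pf (a) A cone on whose span $\psi$ is degenerate contributes zero to both sides. For any other cone, use orthonormal coordinates on its span. Then $A$ becomes a $j\times j$ matrix $Z$ of independent standard Gaussians, and $|\det A_\sigma|=c_\sigma|\det Z|$. Multiplying $Z$ on the right by a random orthogonal matrix changes neither its law nor $|\det Z|$, and it makes the direction of $Z^{-1}\xi$ uniform. So $\sigma$ contributes $Y(\sigma)c_\sigma\angle\sigma\cdot\Ex|\det Z|$.

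(b) By (F1), (F2), and the inequality $(a+a')^+\le a^++a'^+$, the number $\deg(A,X)$ is a convex function of each row of $A$. A Gaussian form for $\psi'$ is a Gaussian form for $\psi$ plus an independent centered one. Apply Jensen's inequality to one row at a time and use (a).

(c) If $A$ has $d$ rows, substitute $\xi=A_\sigma t$ in~(\ref{mass}). In general, the Cauchy-Binet formula gives $\det G_\sigma=\sum_I(\det A_{I,\sigma})^2$. In the term for $I$, use $\psi(p)\ge\|A_Ip\|^2$.\Qed

The next lemma turns powers of $\delta$ into degrees of linear maps.

\begin{lemma}\label{proj}
Let $Y\subseteq N\times N$ be a balanced fan of dimension $j$ with nonnegative weights. Let $\rho\ge1$, and suppose $0\in S\subseteq E$ and $|S|=j+\rho$. Then the degree of
$$
(z,w,v)\mapsto(z_e+w_e-v_e)_{e\in S\setminus0}
$$
on $Y\times\Sigma_{U_{\rho,m}}$ is at most $\deg(\delta^j\cdot Y)$, with equality if $S=E$.
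\end{lemma}

\pf The fan $\Sigma_{U_{\rho,m}}$ is a subdivision of the union of the cones generated by $\rho-1$ unit vectors. So its projection to the coordinates in $S$ is the Bergman fan of the uniform matroid of rank $\rho$ on $S$, with weights 1. Push $Y$ forward by $(z,w)\mapsto(z+w)|_S$, and apply (F3) with ground set $S$. By the projection formula the degree is $\deg(\delta_S^j\cdot Y)$, where $\delta_S=-\min_{e\in S}(z_e+w_e)$. Since $\delta_S\le\delta$ and $\delta_E=\delta$, we are done by (F1).\Qed

Let $M$ be connected with $m\ge3$, and let $0\le k\le r-1$. Define
$$
X_k=\Sigma_{\Tr^kM}\times\Sigma_{M^*}\times\Sigma_{U_{k+2,m}},
$$
which has dimension $d=m-1$, and put
$$
\psi_\eta(z,w,v)=\|z+w-v\|^2+\eta^2\bigl(\|z\|^2+\|v\|^2\bigr).
$$

\begin{proposition}\label{sandwich}
If $0<2m^3\eta<1$, then
$$
b_{k+1}\le V(X_k,\psi_\eta)\le\frac{b_{k+1}}{1-2m^3\eta}.
$$
\end{proposition}

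\pf By (F3), Theorem~\ref{adhthm}, and Lemma~\ref{proj}, the map $z+w-v$ has degree $b_{k+1}$ on $X_k$. So $V(X_k,\psi_0)=b_{k+1}$ by Lemma~\ref{masslem}(c), and the lower bound follows from part (b).

For the upper bound, apply part (c) to the rows $z_e+w_e-v_e$, $\eta z_e$, and $\eta v_e$, where $e\ne0$. Consider a choice $I$ with $j_1$ rows of the second kind and $j_2$ of the third, and put $j=j_1+j_2$. The function $z_e^+$ differs by a linear function from $(-z_e)^+$, and $(-z_e)^+\le\gamma(z)$. The same holds for $v$. By (F1) and (F3), $\deg(A_I,X_k)$ is thus at most $\eta^j$ times the degree of the remaining $d-j$ rows on
$$
\Sigma_{\Tr^{k+j_1}M}\times\Sigma_{M^*}\times\Sigma_{U_{k+2-j_2,m}}.
$$
It is zero if one of these ranks falls below 1. Otherwise Lemma~\ref{proj}, Theorem~\ref{adhthm}, and Lemma~\ref{ratio} give
$$
\deg(A_I,X_k)\le\eta^jb_{k+1+j_1}\le(m\eta)^jb_{k+1}.
$$
For each $j$ there are $\binom dj\binom{2d}j\le(2m^2)^j$ choices of $I$. Now sum over $j\ge0$.\Qed

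For example, let $M$ be a triangle and $k=0$. Then $\Sigma_{M^*}$ is a point and the other two factors are tropical lines in the plane, so $X_0$ has nine maximal cones. The map $z-v$ collapses three of them and covers the plane once with the other six, in agreement with $\beta=1$. For $\eta>0$ all nine cones have positive mass.

The rest of the paper is devoted to the following result.

\begin{theorem}\label{massalg}
Let $X$ be given by oracles for its three matroids, and let $\psi$ be a rational quadratic form on $N^3$ with eigenvalues in $[1/\Lambda,\Lambda]$. Then $V(X,\psi)$ can be approximated with relative error $\eps$, with probability at least $3/4$, in time polynomial in $m$, $\Lambda$, $1/\eps$, and the bit length of $\psi$.
\end{theorem}

\noindent{\bf Proof of Theorem~\ref{coef}, assuming Theorem~\ref{massalg}.}
The polynomial $T_M(x,0)$ is the product of the corresponding polynomials for the components of $M$. These have nonnegative coefficients, and the components can be found in polynomial time. Medians of repeated runs make the failure probabilities small. So we may assume that $M$ is connected and, treating small cases directly, that $m\ge3$. Take $\eta=\eps/(8m^3)$. The eigenvalues of $\psi_\eta$ lie in $[\eta^2/4,4]$, so Theorem~\ref{massalg} and Proposition~\ref{sandwich} give the required estimate.\Qed

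\section{A Poincar\'e Inequality}\label{poin}

Fix a positive definite form $\psi$ and write $|p|=\sqrt{\psi(p)}$. Gradients and normals are taken within each cone, with respect to $\psi$.

Hilbert observed that the Alexandrov-Fenchel inequality is a statement about a spectral gap on the sphere; see~\cite{svh}. We will read Theorem~\ref{hodge} in the same way. Degrees on a fan were interpreted as Euclidean volumes by Nathanson and Ross~\cite{nr}, under a condition on the inner product which we will not need.

For a weighted fan $Y$, let $\mu_Y$ be the signed measure which on each maximal cone $\sigma$ is $Y(\sigma)c_\sigma$ times the standard Gaussian measure of its span. Its total mass is $V(Y,\psi)$, and it does not change under subdivision.

\begin{lemma}\label{parts}
If $Y$ is balanced, $f$ is piecewise linear, and $g$ is constant or piecewise linear, then
$$
\int\bigl(fg-\langle\nabla f,\nabla g\rangle\bigr)\,d\mu_Y=\frac1{\sqrt{2\pi}}\int g\,d\mu_{f\cdot Y}.
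$$
\end{lemma}

\pf Subdivide so that $f$ and $g$ are affine on each cone. Since $\langle p,\nabla f\rangle=f(p)$, the divergence theorem for $ge^{-|p|^2/2}\nabla f$ gives
$$
\int_\sigma\bigl(fg-\langle\nabla f,\nabla g\rangle\bigr)e^{-|p|^2/2}
=\sum_{\tau}f_\sigma(n_{\sigma/\tau})\int_\tau ge^{-|p|^2/2}.
$$
Here $\tau$ runs over the facets of $\sigma$, and $n_{\sigma/\tau}$ is the inward unit normal. The vector $c_\sigma n_{\sigma/\tau}$ is $c_\tau$ times the component of $u_{\sigma/\tau}$ orthogonal to $\tau$. So balancing and~(\ref{div}) show that
$$
\sum_{\sigma\supset\tau}Y(\sigma)c_\sigma f_\sigma(n_{\sigma/\tau})=c_\tau\,(f\cdot Y)(\tau).
$$
Multiply the first display by $Y(\sigma)c_\sigma$, sum over $\sigma$, and normalize.\Qed

Call a function on $X$ {\it Lipschitz} if it is continuous and is Lipschitz on every cone.

\begin{lemma}\label{homog}
Suppose $f$ is Lipschitz on $X$ and positively homogeneous of degree one. If $\int f\,d\mu_X=0$, then $\int f^2\,d\mu_X\le\int|\nabla f|^2\,d\mu_X$.
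\end{lemma}

\pf Let $a$ be a Gaussian form as in Lemma~\ref{masslem}(a). Obtain $a_n$ by rounding its coefficients to multiples of $1/n$, and replacing it by zero if its norm exceeds $n$. Then $\ell_n=\Ex\,a_n^+$ is convex and piecewise linear. For every balanced fan $Y$ of dimension $j$, multilinearity, (F2), and dominated convergence give
$$
\deg(\ell_n^j\cdot Y)\longrightarrow\kappa_jV(Y,\psi).
$$

First let $f$ be any piecewise linear function, with no condition on its mean. By Lemma~\ref{parts},
$$
V(f\cdot X,\psi)=\sqrt{2\pi}\int f\,d\mu_X,\qquad
V(f^2\cdot X,\psi)=2\pi\int\bigl(f^2-|\nabla f|^2\bigr)\,d\mu_X.
$$
Apply Theorem~\ref{hodge} to $f$ and $\ell_n$, and let $n\to\infty$. We obtain
\begin{equation}\label{af}
\kappa_{d-2}\kappa_d\,V(X,\psi)\int\bigl(f^2-|\nabla f|^2\bigr)\,d\mu_X\le\kappa_{d-1}^2\Bigl(\int f\,d\mu_X\Bigr)^2.
\end{equation}

Now let $f$ be Lipschitz and homogeneous. Take finer and finer edgewise subdivisions of the simplices spanned by the generators of the cones. Interpolate $f$ linearly on them and extend homogeneously. These piecewise linear functions converge to $f$ locally uniformly and have uniformly bounded gradients. Hence they converge weakly in the Sobolev space $H^1(\mu_X)$. By Mazur's lemma, some convex combinations of them converge strongly. These are again piecewise linear, so~(\ref{af}) holds for $f$, and the lemma follows.\Qed

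It will be convenient to replace the Gaussian by a density whose logarithm is Lipschitz. Put
$$
\phi_\sigma(t)=\det G_\sigma\;e^{-|p_\sigma(t)|},\qquad W(\sigma)=\int_{\R_{\ge0}^d}\phi_\sigma(t)\,dt,\qquad W=\sum_\sigma W(\sigma).
$$
Let $\nu$ be the probability measure on $X$ with density $\phi_\sigma/W$ on $\sigma$. By polar coordinates, $W$ is $V(X,\psi)$ times a constant depending only on $d$. Under both $\nu$ and the normalization of $\mu_X$, the radius $R=|p|$ is independent of the direction $\theta=p/|p|$, and $\theta$ has the same law in the two cases. Under $\nu$, the radius is distributed as a sum of $d$ independent exponential variables of mean 1.

\begin{theorem}\label{poincare}
Every bounded Lipschitz function $F$ on $X$ satisfies
$$
\Var_\nu F\le7d\;\Ex_\nu|\nabla F|^2.
$$
\end{theorem}

\pf Assume $\Ex_\nu F=0$ and put $H(\theta)=\Ex_RF(R\theta)$. Apply Lemma~\ref{homog} to $f(p)=|p|H(\theta)$. We have $|\nabla f|^2=H^2+|\nabla H|^2$, where $\nabla H$ is the spherical gradient, and the Gaussian mean of $|p|^2$ is $d$. So
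$$
(d-1)\,\Ex H^2\le\Ex|\nabla H|^2\le\Ex R^2\cdot\Ex_\nu|\nabla F|^2=d(d+1)\,\Ex_\nu|\nabla F|^2,
$$
by the Cauchy-Schwarz inequality in the middle step.

The exponential law has Poincar\'e constant 4, so by tensorization the law of $R$ has constant at most $4d$. Thus the expected variance of $F$ given $\theta$ is at most $4d\,\Ex_\nu|\nabla F|^2$. Add the two estimates and use $(d+1)/(d-1)\le3$.\Qed

\section{The Flag Exchange Algorithm}

We are now ready to prove Theorem~\ref{massalg}. A maximal cone of $X$ is a triple of complete flags. Call two maximal cones {\it adjacent} if they differ in exactly one flat. The {\it star} of a cone $\tau$ is the set of maximal cones containing it.

The algorithm is a Metropolis walk on the maximal cones. Walks on the cones of a complete fan were used by Dyer and Frieze~\cite{df}. From the cone $\sigma$, stay put with probability $1/2$, and otherwise do the following.

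\medskip
I) Draw $t\in\R_{\ge0}^d$ with density $\phi_\sigma/W(\sigma)$.

\medskip
II) Choose one of the $d$ flats uniformly. There are at most $m$ other flats which could replace it. Propose each with probability $1/m$, and stay put with the remaining probability.

\medskip
III) Move to the proposed cone $\sigma'$ with probability $\min(1,\phi_{\sigma'}(t)/\phi_\sigma(t))$.

\medskip
\noindent For adjacent cones define
$$
Q(\sigma,\sigma')=\int_{\R_{\ge0}^d}\min(\phi_\sigma,\phi_{\sigma'})\,dt.
$$
The transition probabilities satisfy $W(\sigma)P(\sigma,\sigma')=Q(\sigma,\sigma')/(2dm)$. So the walk is reversible, with stationary distribution $W(\sigma)/W$.

Three lemmas will show that it mixes rapidly. Put $K=4m\sqrt\Lambda$ and $L=3K^2$. Each generator has entries in $\{0,\pm1\}$, at most $m$ of them nonzero. Each $t_i$ is a difference of two coordinates of $p_\sigma(t)$, and $d\le3m$. It follows that the eigenvalues of every $G_\sigma$ lie in $[K^{-2},K^2]$.

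Define $G_\tau$, $\phi_\tau$, and $W(\tau)$ for a cone $\tau$ of any dimension just as for a maximal one, with $W(\{0\})=1$.

\begin{lemma}\label{star}
Let $\tau$ be a cone of codimension $k\ge1$.
\begin{enumerate}
\item[(a)] The star of $\tau$ has at most $m^k$ members and is connected under adjacency.
\item[(b)] Let $\sigma$ be in the star and $h\le1/K$. The integral of $\phi_\sigma$ over the set where the $k$ coordinates not belonging to $\tau$ are at most $h$ is no more than $(Lh)^kW(\tau)$.
\item[(c)] Adjacent members of the star satisfy $Q(\sigma,\sigma')\ge(LK)^{-k}W(\tau)$.
\end{enumerate}
\end{lemma}

\pf (a) Fill in the missing flats from the bottom up. Each is the closure of its predecessor and one new element, which gives the count.

For connectivity it is enough to join two maximal chains in one interval of a lattice of flats. Suppose they agree through rank $i$, and let $e$ be an element which enters the second at rank $i+1$. If $e$ enters the first at rank $j>i+1$, replace its flat $F_{j-1}$ by the closure of $F_{j-2}\cup e$. Repeating this makes the chains agree through rank $i+1$, and we continue upward.

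(b) and (c) The ratio $\det G_\sigma/\det G_\tau$ is the determinant of a $k\times k$ Schur complement, so it lies in $[K^{-2k},K^{2k}]$. If the $k$ extra coordinates are at most $1/K$, setting them to zero changes $|p_\sigma(t)|$ by at most $k$. On this set $\phi_\sigma$ is therefore within a factor $L^k$ of $\phi_\tau$, evaluated at the remaining coordinates. Integrate the extra coordinates over $[0,h]^k$ for (b), and over $[0,1/K]^k$ for (c).\Qed

Let $g$ be a function on the maximal cones, and put
$$
\cE(g)=\sum_{\{\sigma,\sigma'\}}Q(\sigma,\sigma')\,(g(\sigma)-g(\sigma'))^2,
$$
summed over adjacent pairs. Let $\osc(\tau)$ be the maximum minus the minimum of $g$ on the star of $\tau$. For $p=p_\sigma(t)$ and $s>0$, let $\tau_s(p)$ be the cone generated by those $u_i$ with $t_i>s$. It depends only on $p$ and $s$. Finally, fix
$$
h=\frac1{2dm^2L^2K}.
$$

The bounds in Lemma~\ref{star} are exponential in $k$. They suffice because the chance of being within $h$ of a cone of codimension $k$ decays at a faster exponential rate.

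\begin{lemma}\label{osc}
We have $\Ex_\nu\osc(\tau_h(p))^2\le\cE(g)/W$.
\end{lemma}

\pf Maximal cones have oscillation zero, so let $\tau$ have codimension $k\ge1$. By Lemma~\ref{star}(a) and (b),
$$
W\cdot\nu\{p:\tau_h(p)=\tau\}\le(mLh)^kW(\tau).
$$
Join the cones where $g$ is largest and smallest by a path in the star, of length less than $m^k$. The Cauchy-Schwarz inequality and Lemma~\ref{star}(c) give
$$
W(\tau)\osc(\tau)^2\le(mLK)^k\sum Q(\sigma,\sigma')\,(g(\sigma)-g(\sigma'))^2,
$$
where the sum is over adjacent pairs in the star. A given pair lies in the stars of $\binom{d-1}{k-1}\le d^k$ cones of codimension $k$. Summing over $\tau$, we get
$$
W\,\Ex_\nu\osc(\tau_h(p))^2\le\cE(g)\sum_{k\ge1}(dm^2L^2Kh)^k=\cE(g).\Qed
$$

\begin{lemma}\label{gap}
The inverse spectral gap of the walk is at most $2dm\,(2+14d^2K^2/h^2)$, which is polynomial in $m$ and $\Lambda$.
\end{lemma}

\pf Extend $g$ to all cones by giving $\tau$ the value of some fixed member of its star. Define
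$$
F(p)=\frac1h\int_0^hg(\tau_s(p))\,ds.
$$
Changing one coordinate $t_i$ by $\zeta$ alters the integrand only on an interval of length at most $|\zeta|$. So $F$ is bounded and Lipschitz.

Let $p$ be in the interior of $\sigma$. For $s\le h$ the cone $\tau_s(p)$ contains $\tau_h(p)$, and so does $\sigma$. Hence $|F(p)-g(\sigma)|\le\osc(\tau_h(p))$. For the same reason, almost everywhere
$$
\Bigl|\frac{\partial F}{\partial t_i}\Bigr|\le\frac{\osc(\tau_h(p))}h,
\qquad\mbox{so that}\qquad
|\nabla F|^2\le\frac{dK^2}{h^2}\osc(\tau_h(p))^2.
$$
Regard $g$ as a function on $X$, defined almost everywhere. By Theorem~\ref{poincare} and Lemma~\ref{osc},
$$
\Var_\nu g\le2\,\Ex_\nu(F-g)^2+2\Var_\nu F\le\Bigl(2+\frac{14d^2K^2}{h^2}\Bigr)\frac{\cE(g)}W.
$$
The Dirichlet form of the walk is $\cE(g)/(2dmW)$, and the lemma follows.\Qed

\noindent{\bf Proof of Theorem~\ref{massalg}.}
We first show how to sample from $\nu$. We then find one form whose mass is known, and finally compare $\psi$ with it.

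Step II uses polynomially many oracle calls. For Step I, note that $t_i\le K|p_\sigma(t)|$ and that $|p_\sigma(t)|$ has mean $d$. So $t$ lies in the cube $[0,Kd/\zeta]^d$ except with probability $\zeta$. On this cube $\log\phi_\sigma$ is concave and $K$-Lipschitz. Applegate and Kannan~\cite{ak} showed that such a density can be sampled within total variation distance $\zeta$, in time polynomial in the dimension, the side of the cube, the Lipschitz constant, and $1/\zeta$. Square roots and exponentials need only be computed to polynomially many bits. We take $\zeta$ small compared with the reciprocal of the total number of steps, so these errors are negligible.

There are at most $m^d$ maximal cones, and each has $K^{-3d}\le W(\sigma)\le(K^3\sqrt d)^d$. Thus the logarithm of the smallest stationary probability is polynomially bounded in absolute value. By Lemma~\ref{gap}, the walk mixes in polynomial time from any starting cone. One more use of Step I then gives an approximate sample from $\nu$.

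Next, choose a basis containing $0$ in each of the three matroids. Their other elements index a set $B$ of $d$ coordinates of $N^3$. Put
$$
\psi^*(p)=\sum_{i\in B}p_i^2+\eta^2\sum_{i\notin B}p_i^2,\qquad\eta=\frac\eps{100m^2}.
$$
Consider the projection of $X$ to any $d$ coordinates. It is injective on a maximal cone only if, in each factor, the chosen elements together with $0$ meet every difference $F_i\setminus F_{i-1}$ of the flag exactly once. In that case they form a basis, the determinant is $\pm1$, and the flag is determined by the order of the coordinates of the image point. So the degree is 1 if the chosen elements and $0$ form a basis in each factor, and it is 0 otherwise. Lemma~\ref{masslem}(b) and (c) now give
$$
1\le V(X,\psi^*)\le\sum_{j\ge0}(9m^2\eta)^j\le1+\eps/10.
$$

It remains to estimate $V(X,\psi)/V(X,\psi^*)$. We use a telescoping product, as is usual in such arguments~\cite{jvv}. Join each of $\psi$ and $\psi^*$ to $\psi+\psi^*$ by a line segment. All the forms on these segments have eigenvalues in $[1/\Lambda',\Lambda']$, with $\Lambda'$ polynomial in $m$, $\Lambda$, and $1/\eps$. So the segments can be cut into a polynomial number $J$ of steps $\psi'\to\psi''$ such that
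$$
\psi'\le\psi''\le(1+1/d)\psi'.
$$
For one step, $V(X,\psi'')/V(X,\psi')$ is the mean of $\phi''_\sigma(t)/\phi'_\sigma(t)$ under the measure $\nu$ belonging to $\psi'$. This random variable lies between $0$ and $(1+1/d)^d<3$, and its mean is at least 1 by Lemma~\ref{masslem}(b). By Hoeffding's inequality, polynomially many samples estimate it with relative error $\eps/(10J)$ and failure probability $1/(10J)$. Multiplying the estimates along each segment and taking the quotient gives $V(X,\psi)$ with the required accuracy.\Qed

This completes the proofs of Theorems~\ref{coef} and~\ref{square}.

\end{document}
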